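\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}

\def\J{{\mathbf J}}
\def\K{{\mathbf K}}
\def\h{{\mathbf h}}
\def\0{{\mathbf 0}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\eps{\varepsilon}

\title[Infrared bounds]{Infrared bounds without reflection positivity for long-range and high-dimensional Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

The infrared bound of Fr\"ohlich, Simon and Spencer~\cite{FSS76} rests on reflection positivity, which holds for nearest-neighbor couplings and for certain special long-range ones~\cite{FILS78,AF88}. Finding a proof that avoids this property is the first open problem in~\cite[Section~8]{Bis09}. The existing substitutes, lace expansions~\cite{Sak07,HHS08,CS15} and the random walk method of~\cite{DMPS26}, need a small parameter and work only above the upper critical dimension; for long-range percolation, a spatially averaged bound without these restrictions was obtained in~\cite{Hut22}. We prove the infrared bound, up to a multiplicative constant, for all Ising ferromagnets with couplings comparable to $|x|^{-d-\alpha}$, $0<\alpha<2$, in every dimension and at every temperature. We also prove it, up to the critical point, for arbitrary couplings when $d\geq 6$. No small parameter is needed, and no lattice symmetry other than translation invariance.

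Let $V$ be a finite set, and let $\J=(J_{uv})_{u,v\in V}$ be a symmetric matrix with nonnegative entries and zero diagonal; we call such a matrix \textit{ferromagnetic}. For $\h\in\R^V$, write $\langle\cdot\rangle_{\J,\h}$ for the expectation under the probability measure on $\{-1,+1\}^V$ with weights proportional to
\[\exp\left[\frac12\sum_{u,v\in V}J_{uv}\sigma_u\sigma_v+\sum_{u\in V}h_u\sigma_u\right].\]
Sums over $u,v$ always run over ordered pairs. The \textit{correlation matrix} $G_{\J}:=(\langle\sigma_u\sigma_v\rangle_{\J,\0})_{u,v\in V}$ is strictly positive definite, since every configuration has positive probability.

A \textit{coupling function} on $\Z^d$ is a map $J:\Z^d\to[0,\infty)$ such that $J_0=0$, $J_x=J_{-x}$, $\sum_xJ_x=1$, and the support of $J$ generates the group $\Z^d$. Take $V=\Lambda_L:=[-L,L]^d\cap\Z^d$, $J_{uv}=\beta J_{u-v}$ and $\h=\0$. By the Griffiths inequalities, the correlations increase as $L\to\infty$ to those of a translation-invariant state $\langle\cdot\rangle_\beta$. Set
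\[G_\beta(x):=\langle\sigma_0\sigma_x\rangle_\beta,\qquad \chi(\beta):=\sum_{x}G_\beta(x),\qquad \beta_c:=\sup\{\beta:\chi(\beta)<\infty\}>0;\]
this is the usual critical point~\cite{ABF87}. For $k\in\T^d:=\R^d/2\pi\Z^d$, identified with $[-\pi,\pi)^d$, and $\beta<\beta_c$, let
\[\hat G_\beta(k):=\sum_xG_\beta(x)e^{ik\cdot x}\geq0,\qquad \eps(k):=\sum_xJ_x(1-\cos (k\cdot x))\in[0,2].\]
Our assumption on the support of $J$ gives $\eps(k)\geq c_J|k|^2$ for some $c_J>0$. The model on the torus $(\Z/L\Z)^d$ has couplings $\beta\sum_{z\in\Z^d}J_{u-v+Lz}$ for $u\neq v$; there $\hat G_\beta(k)$ is defined by the analogous finite sum, for $k\in(2\pi/L)\Z^d$ and any $\beta$. Finally, let $\vartheta(t)\in[0,\pi]$ be the distance from $t\in\R$ to $2\pi\Z$.

\begin{theorem}\label{thm:long}
	Let $d\geq1$ and let $J$ be a coupling function on $\Z^d$. Then for any $\beta\in(0,\beta_c)$ and any $k\in\T^d\setminus\{0\}$,
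	\begin{equation}\label{eq:cubic}
		\hat G_\beta(k)\leq\frac{\pi^3}{\beta\sum_xJ_x\,\vartheta(k\cdot x)^3}.
	\end{equation}
	In particular, if $J_x\geq c|x|^{-d-\alpha}$ for all $x\neq0$, where $c>0$ and $\alpha\in(0,2)$, then
	\begin{equation}\label{eq:long}
		\hat G_\beta(k)\leq\frac{C(d,\alpha,c)}{\beta|k|^{\alpha}}.
	\end{equation}
	Both bounds also hold on every torus $(\Z/L\Z)^d$, for all $\beta>0$.
\end{theorem}

\begin{theorem}\label{thm:high}
	Let $J$ be a coupling function on $\Z^d$. If $d\geq6$, then the bubble condition
	\begin{equation}\label{eq:bubble}
		\sup_{\beta<\beta_c}\sum_xG_\beta(x)^2<\infty
	\end{equation}
	holds. In any dimension, \eqref{eq:bubble} implies that for some $C=C(J)<\infty$,
	\begin{equation}\label{eq:IRB}
		\hat G_\beta(k)\leq\frac{C}{\eps(k)},\qquad\forall \beta<\beta_c,\ \forall k\in\T^d\setminus\{0\}.
	\end{equation}
\end{theorem}

\begin{remark}
	Reflection positivity, when available, gives $\hat G_\beta\leq1/(\beta\eps)$. If $J_x$ is comparable to $|x|^{-d-\alpha}$ with $\alpha\in(0,2)$, then $\eps(k)$ is comparable to $|k|^\alpha$, so \eqref{eq:long} is this bound up to a constant, including in the range $d\leq2\alpha$. For $d\geq5$, \eqref{eq:IRB} implies \eqref{eq:bubble} by Parseval's identity, so the two are equivalent. We do not recover the constant $1$, and for finite-range couplings in $d\leq5$ our unconditional result is only $\hat G_\beta(k)\leq C/(\beta|k|^3)$.
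\end{remark}

We write $(f,g):=\sum_uf_ug_u$, $t^-:=\max\{-t,0\}$ and $\langle X;Y\rangle:=\langle XY\rangle-\langle X\rangle\langle Y\rangle$. For symmetric matrices, $A\succeq B$ means that $A-B$ is positive semidefinite. Plane waves are eigenvectors of convolution by $G_\beta$, so an upper bound on $\hat G_\beta$ amounts to a lower bound on the inverse correlation matrix. Theorem~\ref{thm:long} will be deduced from the following statement about arbitrary finite ferromagnets.

\begin{proposition}\label{prop:mono}
	If $\J'$ and $\J-\J'$ are ferromagnetic matrices on $V$, then
	\begin{equation}\label{eq:mono}
		G_{\J}^{-1}+\J\succeq G_{\J'}^{-1}+\J'.
	\end{equation}
	Consequently, for any ferromagnetic $\J$ and any $\psi\in\R^V$,
	\begin{equation}\label{eq:nodal}
		(\psi,G_{\J}^{-1}\psi)\geq\sum_{u,v}J_{uv}(\psi_u\psi_v)^-.
	\end{equation}
\end{proposition}

The monotonicity comes from the sign of the fourth Ursell function. At zero field, for $x,y,u,v\in V$ with repetitions allowed, define
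\begin{equation}\label{eq:DN}
	D^{xy}_{uv}:=\langle\sigma_x\sigma_y;\sigma_u\sigma_v\rangle,\qquad
	N^{xy}_{uv}:=\langle\sigma_x\sigma_u\rangle\langle\sigma_y\sigma_v\rangle+\langle\sigma_x\sigma_v\rangle\langle\sigma_y\sigma_u\rangle-D^{xy}_{uv}.
\end{equation}
Thus $-N^{xy}_{uv}$ is the joint cumulant of $\sigma_x,\sigma_y,\sigma_u,\sigma_v$. The Griffiths and Lebowitz~\cite{Leb74} inequalities say that $D^{xy}_{uv}\geq0$ and $N^{xy}_{uv}\geq0$. Entrywise positivity does not control oscillating test functions, and we need a version for quadratic forms. We extract it from the inequality of Ding, Song and Sun~\cite[Corollary~1.3]{DSS23} (see~\cite{ABBD26,Ho26} for other proofs): for ferromagnetic $\J$,
\begin{equation}\label{eq:DSS}
	\langle\sigma_x;\sigma_y\rangle_{\J,\h}\leq\langle\sigma_x;\sigma_y\rangle_{\J,\0},\qquad\forall \h\in\R^V,\ \forall x,y\in V.
\end{equation}

\begin{lemma}\label{lem:psd}
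	For any ferromagnetic $\J$ and any $x,y\in V$, the matrix $N^{xy}:=(N^{xy}_{uv})_{u,v\in V}$ is positive semidefinite.
\end{lemma}
\begin{proof}
	Fix $f\in\R^V$. By \eqref{eq:DSS}, the smooth function $s\mapsto\langle\sigma_x;\sigma_y\rangle_{\J,sf}$ is maximal at $s=0$. Its second derivative there is $-(f,N^{xy}f)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mono}]
	Let $\K:=\J-\J'$ and $G_t:=G_{\J'+t\K}$ for $t\in[0,1]$. By \eqref{eq:DN} and Lemma~\ref{lem:psd},
	\begin{equation}\label{eq:derivative}
		\frac{dG_t}{dt}=\frac12\sum_{x,y}K_{xy}D^{xy}=G_t\K G_t-\frac12\sum_{x,y}K_{xy}N^{xy}\preceq G_t\K G_t,
	\end{equation}
	where $D$ and $N$ are evaluated at $\J'+t\K$. Hence
	\[\frac{d}{dt}G_t^{-1}=-G_t^{-1}\frac{dG_t}{dt}G_t^{-1}\succeq-\K,\]
	and integrating over $t$ gives \eqref{eq:mono}.

	For \eqref{eq:nodal}, we cut the system where $\psi$ changes sign, as in Courant's nodal domain theorem. Take $K_{uv}:=J_{uv}$ if $\psi_u\psi_v<0$ and $K_{uv}:=0$ otherwise, and put $\J':=\J-\K$. Then \eqref{eq:mono} yields
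	\[(\psi,G_{\J}^{-1}\psi)\geq(\psi,G_{\J'}^{-1}\psi)-(\psi,\K\psi)\geq\sum_{u,v}J_{uv}(\psi_u\psi_v)^-.\qedhere\]
\end{proof}

Next we apply \eqref{eq:nodal} to a wave with a uniformly distributed phase. A single harmonic suffices for Theorem~\ref{thm:long}; several will be needed for the bubble condition when $d=6$.

\begin{lemma}\label{lem:wave}
	Let $\beta<\beta_c$, $k\in\T^d$ and $b_1,\dots,b_n\in\R$, and define $F(t):=\sum_{j=1}^nb_j\hat G_\beta(jk)\sin(jt)$. Then
	\begin{equation}\label{eq:wave}
		\sum_{j=1}^nb_j^2\hat G_\beta(jk)\geq\frac{\beta}{\pi}\sum_xJ_x\int_0^{2\pi}\big(F(t)F(t+k\cdot x)\big)^-dt.
	\end{equation}
	The same holds on $(\Z/L\Z)^d$ for all $\beta>0$ and $k\in(2\pi/L)\Z^d$.
\end{lemma}
\begin{proof}
	Let $f:\Z^d\to\R$ have finite support. Apply \eqref{eq:nodal} in a large box with $\psi=G_{\J}f$, and let the box increase to $\Z^d$. Fatou's lemma gives
	\begin{equation}\label{eq:infinite}
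		(f,G_\beta*f)\geq\beta\sum_{u,x}J_x\big((G_\beta*f)_u(G_\beta*f)_{u+x}\big)^-.
	\end{equation}
	For $t\in[0,2\pi]$, set $f^t_u:=\sum_jb_j\sin(j(t+k\cdot u))$. Since $G_\beta$ is even, $(G_\beta*f^t)_u=F(t+k\cdot u)$. We use \eqref{eq:infinite} with $f=f^t1_{\Lambda_L}$, integrate over $t$, and divide by $\pi|\Lambda_L|$. The left side becomes
	\[\sum_{j=1}^n\frac{b_j^2}{|\Lambda_L|}\sum_{u,v\in\Lambda_L}G_\beta(u-v)\cos(jk\cdot(u-v)),\]
	which converges to the left side of \eqref{eq:wave} as $L\to\infty$. On the right side, keep only the terms with $x\in\Lambda_R$ and $u\in\Lambda_{L-2R}$. For these,
	\[\big|(G_\beta*f)_u(G_\beta*f)_{u+x}-F(t+k\cdot u)F(t+k\cdot u+k\cdot x)\big|\leq2\chi(\beta)\Big(\sum_j|b_j|\Big)^2\sum_{z\notin\Lambda_R}G_\beta(z).\]
	The shift $k\cdot u$ disappears upon integration over $t$. Letting $L\to\infty$ and then $R\to\infty$ proves \eqref{eq:wave}. On a torus we take $f=f^t$, and no limit is involved.
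\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
	The argument is the same on $\Z^d$ and on a torus. For $\vartheta\in(0,\pi]$,
	\[\int_0^{2\pi}\big(\sin t\,\sin(t+\vartheta)\big)^-dt=2\int_0^\vartheta\sin s\,\sin(\vartheta-s)\,ds=\sin\vartheta-\vartheta\cos\vartheta\geq\frac{\vartheta^3}{\pi^2}.\]
	The last inequality is an equality at $\vartheta=\pi$, and it holds for smaller $\vartheta$ because
	\[\frac{\sin\vartheta-\vartheta\cos\vartheta}{\vartheta^3}=\int_0^1s^2\,\frac{\sin(s\vartheta)}{s\vartheta}\,ds\]
	is decreasing on $(0,\pi]$. So Lemma~\ref{lem:wave} with $n=1$ and $b_1=1$ gives
	\[\hat G_\beta(k)\geq\frac{\beta\hat G_\beta(k)^2}{\pi^3}\sum_xJ_x\,\vartheta(k\cdot x)^3,\]
	which is \eqref{eq:cubic}.

	Suppose now that $J_x\geq c|x|^{-d-\alpha}$. Choose a coordinate $i$ with $|k_i|$ maximal, let $e_i$ be the corresponding unit vector, and let $R:=\lceil\pi/(2|k_i|)\rceil$. Then $\pi/2\leq R|k_i|\leq3\pi/2$, so $\vartheta(k\cdot Re_i)\geq\pi/2$. By the triangle inequality for $\vartheta$, for each $x\in\Lambda_R$ there is $y\in\{x,x+Re_i\}$ with $\vartheta(k\cdot y)\geq\pi/4$. Hence $\Lambda_{2R}\setminus\{0\}$ contains at least $|\Lambda_R|/2$ such points $y$, and
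	\[\sum_xJ_x\,\vartheta(k\cdot x)^3\geq\frac{|\Lambda_R|}{2}\,c\,(2R\sqrt d)^{-d-\alpha}\left(\frac\pi4\right)^3\geq c'|k|^\alpha\]
	with $c'=c'(d,\alpha,c)>0$. This proves \eqref{eq:long}.
\end{proof}

Since $1-\cos t\leq\vartheta(t)^2/2$, Jensen's inequality gives $\sum_xJ_x\vartheta(k\cdot x)^3\geq(2\eps(k))^{3/2}$. Therefore \eqref{eq:cubic} implies
\begin{equation}\label{eq:apriori}
	\beta\hat G_\beta(k)\leq11\,\eps(k)^{-3/2},\qquad\forall\beta<\beta_c.
\end{equation}
To lower the exponent from $3/2$ to $1$, we need an inequality relating $\hat G_\beta(k)$ to the values of $\hat G_\beta$ at other momenta. From now on, $D$ and $N$ refer to $\langle\cdot\rangle_\beta$ unless stated otherwise. Aizenman's tree diagram bound~\cite{Aiz82}, valid for all ferromagnetic pair interactions, reads
\begin{equation}\label{eq:tree}
	N^{xy}_{uv}\leq2\sum_wG_\beta(x-w)G_\beta(y-w)G_\beta(u-w)G_\beta(v-w).
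\end{equation}
For $\beta<\beta_c$, it shows that
\begin{equation}\label{eq:rho}
	\rho_\beta(u-v):=\frac{1}{2\chi(\beta)^2}\sum_{x,y}N^{xy}_{uv}\qquad\text{satisfies}\qquad0\leq\rho_\beta\leq G_\beta*G_\beta.
\end{equation}
We have $\rho_\beta(0)=1$ because $N^{xy}_{00}=2G_\beta(x)G_\beta(y)$, and $\rho_\beta$ is of positive type by Lemma~\ref{lem:psd}. By Bochner's theorem, there is a symmetric probability measure $\nu_\beta$ on $\T^d$ with
\[\rho_\beta(z)=\int e^{ip\cdot z}\,\nu_\beta(dp),\qquad\forall z\in\Z^d.\]

\begin{lemma}\label{lem:twist}
	For any $\beta\in(0,\beta_c)$ and any $k\in\T^d$,
	\begin{equation}\label{eq:twist}
		\eps(k)^2\hat G_\beta(k)\leq\frac{\eps(k)}{\beta}+\int\big(\eps(p+k)-\eps(p)\big)^2\hat G_\beta(p+k)\,\nu_\beta(dp).
	\end{equation}
\end{lemma}
\begin{proof}
	We start with a ferromagnetic matrix $\J$ on a finite set $V$. Two independent copies $\sigma,\tau$ of the zero-field model form a four-state clock model~\cite{Suz67}: define $\theta\in\Omega:=(\frac\pi2\Z/2\pi\Z)^V$ by $\sigma_u+i\tau_u=(1+i)e^{i\theta_u}$. With $\theta_{uv}:=\theta_u-\theta_v$,
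	\[2\cos\theta_{uv}=\sigma_u\sigma_v+\tau_u\tau_v,\qquad2\sin\theta_{uv}=\tau_u\sigma_v-\sigma_u\tau_v.\]
	Let $(a_{uv})$ be a real antisymmetric matrix. For $s\in\R$, let $E_s$ be the expectation on $\Omega$ with weights proportional to $e^{H_s}$, where
	\[H_s(\theta):=\sum_{u,v}J_{uv}\cos(\theta_{uv}-sa_{uv}).\]
	Thus $E_0$ is the expectation for the pair $(\sigma,\tau)$. For any $x,y\in V$,
	\begin{equation}\label{eq:MMP}
		E_s[\cos\theta_{xy}]\leq E_0[\cos\theta_{xy}].
	\end{equation}
	This is the clock version of an inequality of Messager, Miracle-Sol\'e and Pfister~\cite{MMP78}, and we recall its proof by Ginibre's method~\cite{Gin70}. Up to a positive factor, the right side of \eqref{eq:MMP} minus the left side is
	\[\sum_{\theta,\theta'\in\Omega}(\cos\theta_{xy}-\cos\theta'_{xy})\,e^{H_0(\theta)+H_s(\theta')}.\]
	Let $\Gamma$ be the group of pairs $(\varphi,\varphi')$ of elements of $(\frac\pi4\Z/2\pi\Z)^V$ that lie in the same coset of $\Omega$. The map $(\varphi,\varphi')\mapsto(\theta,\theta')=(\varphi-\varphi',\varphi+\varphi')$ is a homomorphism from $\Gamma$ onto $\Omega^2$. So the last sum is a positive multiple of
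	\[\sum_{(\varphi,\varphi')\in\Gamma}\sin\varphi_{xy}\sin\varphi'_{xy}\exp\left[2\sum_{u,v}J_{uv}\cos\left(\varphi_{uv}-\frac{sa_{uv}}2\right)\cos\left(\varphi'_{uv}-\frac{sa_{uv}}2\right)\right].\]
	Expanding the exponential gives a nonnegative combination of terms $\sum_\Gamma\Phi(\varphi)\Phi(\varphi')$ with $\Phi$ real. Each such term is a sum of squares, one for each coset of $\Omega$. This proves \eqref{eq:MMP}.

	Put $A_{uv}:=J_{uv}a_{uv}$. The first two derivatives of $H_s$ at $s=0$ are
	\[H'=\sum_{u,v}A_{uv}\tau_u\sigma_v,\qquad H''=-\frac12\sum_{u,v}J_{uv}a_{uv}^2(\sigma_u\sigma_v+\tau_u\tau_v).\]
	Since $E_0[H']=0$, the second derivative of $E_s[\cos\theta_{xy}]$ at $s=0$ is the covariance under $E_0$ of $(\sigma_x\sigma_y+\tau_x\tau_y)/2$ and $(H')^2+H''$. It is nonpositive by \eqref{eq:MMP}. Using the independence of $\sigma,\tau$ and the antisymmetry of $A$, we obtain
	\begin{equation}\label{eq:second}
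		\sum_{u,v,u',v'}A_{uv}A_{u'v'}D^{xy}_{uu'}\,(G_{\J})_{vv'}\leq\frac12\sum_{u,v}J_{uv}a_{uv}^2D^{xy}_{uv},
	\end{equation}
	with $D$ evaluated in the finite system.

	Now take $V=\Lambda_L$, $J_{uv}=\beta J_{u-v}$ and $a_{uv}=g_u-g_v$, where $g:\Z^d\to\R$ has finite support. Then $\sum_{u,v\in\Z^d}|A_{uv}|<\infty$, so \eqref{eq:second} passes to the limit $L\to\infty$. We may then sum over $x,y\in\Z^d$, because $D\geq0$ and
	\begin{equation}\label{eq:sumD}
		\sum_{x,y}D^{xy}_{uv}=2\chi(\beta)^2\big(1-\rho_\beta(u-v)\big)\leq2\chi(\beta)^2.
	\end{equation}
	The result is
	\begin{equation}\label{eq:summed}
		\sum_{u,v,u',v'}A_{uv}\overline{A_{u'v'}}\,\big(1-\rho_\beta(u-u')\big)G_\beta(v-v')\leq\frac\beta2\sum_{u,v}J_{u-v}|g_u-g_v|^2.
	\end{equation}
	Adding the inequalities for the real and imaginary parts shows that \eqref{eq:summed} also holds for complex $g$. Let $\mu:=\delta_0-\nu_\beta$, $\hat g(k):=\sum_ug_ue^{ik\cdot u}$, and let $dk$ denote normalized Lebesgue measure on $\T^d$. Then $1-\rho_\beta(z)=\int e^{-ip\cdot z}\mu(dp)$, $G_\beta(z)=\int e^{iq\cdot z}\hat G_\beta(q)\,dq$, and
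	\[\sum_{u,v}A_{uv}e^{-ip\cdot u+iq\cdot v}=\beta\,\hat g(q-p)\big(\eps(p)-\eps(q)\big).\]
	With $q=p+k$, \eqref{eq:summed} becomes
	\[\int|\hat g(k)|^2\left[\beta^2\int\big(\eps(p+k)-\eps(p)\big)^2\hat G_\beta(p+k)\,\mu(dp)-\beta\eps(k)\right]dk\leq0.\]
	The bracket is continuous in $k$, and $|\hat g|^2$ can be a Fej\'er kernel centered at any point. So the bracket is nonpositive everywhere, which is \eqref{eq:twist}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
	All constants in this proof depend only on $J$. We establish three claims, and then combine the last two with Lemma~\ref{lem:twist} and \eqref{eq:apriori}.

	\begin{claim}\label{claim1}
		If $d\geq6$, then \eqref{eq:bubble} holds.
	\end{claim}
	Choose a finite subset $X$ of the support of $J$ that spans $\R^d$, and set
	\[r:=\frac1{\max_{x\in X}|x|}\leq1,\qquad c_0:=\min_{|\xi|=1}\sum_{x\in X}J_x|\xi\cdot x|^3>0.\]
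	Fix a unit vector $\xi$, and apply Lemma~\ref{lem:wave} with $k=r\xi/n$ and $b_j=j$. Let $S:=\sum_{j=1}^nj^2\hat G_\beta(jk)$. The function $F$ is odd, and $F(t)\geq2St/\pi$ for $0\leq t\leq1/n$. For $x\in X$ we have $\vartheta:=|k\cdot x|\leq1/n$, so
	\[\int_0^{2\pi}\big(F(t)F(t+k\cdot x)\big)^-dt\geq\int_0^\vartheta F(s)F(\vartheta-s)\,ds\geq\frac{2S^2\vartheta^3}{3\pi^2}.\]
	Thus \eqref{eq:wave} gives $\beta(r/n)^3S\leq3\pi^3/(2c_0)$. The left side is a Riemann sum of a continuous function, and letting $n\to\infty$ we get
	\begin{equation}\label{eq:line}
		\beta\int_0^rs^2\hat G_\beta(s\xi)\,ds\leq\frac{3\pi^3}{2c_0}.
	\end{equation}
	By \eqref{eq:apriori}, $\beta\hat G_\beta(k)\leq C|k|^{-3}$. Parseval's identity and polar coordinates on $\{|k|\leq r\}$ then give
	\[\beta^2\sum_xG_\beta(x)^2\leq C'+C'\sup_{|\xi|=1}\beta\int_0^rs^{d-4}\hat G_\beta(s\xi)\,ds.\]
	When $d\geq6$, \eqref{eq:line} bounds the right side uniformly in $\beta<\beta_c$. Since $G_\beta(x)$ is increasing in $\beta$, Claim~\ref{claim1} follows.

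	For the rest of the proof, $d$ is arbitrary and we assume \eqref{eq:bubble}. For $\delta>0$, define
	\[\eta(\delta):=\sup_{\beta<\beta_c}\,\sup_{k\in\T^d}\nu_\beta\{p:\eps(p+k)\leq\delta\}.\]

	\begin{claim}\label{claim2}
		$\eta(\delta)\to0$ as $\delta\downarrow0$.
	\end{claim}
	Let $P_\delta$ be the law at time $1/\delta$ of the continuous-time random walk from $0$ with jump rates $J$, so that $\hat P_\delta=e^{-\eps/\delta}$. By \eqref{eq:bubble} and monotone convergence, $G_*:=\sup_{\beta<\beta_c}G_\beta$ belongs to $\ell^2(\Z^d)$. Using \eqref{eq:rho},
	\begin{align*}
		e^{-1}\nu_\beta\{p:\eps(p+k)\leq\delta\}&\leq\int\hat P_\delta(p+k)\,\nu_\beta(dp)=\sum_zP_\delta(z)\rho_\beta(z)\cos(k\cdot z)\\
		&\leq\sum_zP_\delta(z)(G_**G_*)(z)=\int e^{-\eps(q)/\delta}\,\hat G_*(q)^2\,dq.
	\end{align*}
	The last integral tends to $0$ by dominated convergence, which proves Claim~\ref{claim2}.

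	The first bound in the next claim is the classical consequence of the bubble condition~\cite{Aiz82,AG83}; here it has a short proof.

	\begin{claim}\label{claim3}
		There is $C_1<\infty$ such that, for $0<t\leq\beta<\beta_c$ and any $k$ with $\hat G_\beta(k)>0$,
		\[\chi(\beta-t)\leq\frac{C_1}t,\qquad\frac1{\hat G_{\beta-t}(k)}\leq\frac1{\hat G_\beta(k)}+t.\]
	\end{claim}
	Integrate the identity in \eqref{eq:derivative} along the couplings $\beta J_{u-v}$ in $\Lambda_L$, and let $L\to\infty$. This is justified by dominated convergence, since in every volume
	\[0\leq D^{xy}_{0z}\leq G_\beta(x)G_\beta(y-z)+G_\beta(x-z)G_\beta(y).\]
	The same bound allows us to sum against $e^{ik\cdot z}$. Hence $\beta\mapsto\hat G_\beta(k)$ is locally Lipschitz on $[0,\beta_c)$, and for almost every $\beta$,
	\begin{equation}\label{eq:dbeta}
		\frac{\partial\hat G_\beta(k)}{\partial\beta}=\frac12\sum_{x,y,z}J_{x-y}D^{xy}_{0z}e^{ik\cdot z}=(1-\eps(k))\hat G_\beta(k)^2-\hat W(k),
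	\end{equation}
	where $W(u-v):=\frac12\sum_{x,y}J_{x-y}N^{xy}_{uv}$. The function $W$ is summable by \eqref{eq:tree} and of positive type by Lemma~\ref{lem:psd}, so $\hat W\geq0$. Therefore $\partial_\beta\hat G_\beta(k)\leq\hat G_\beta(k)^2$, which integrates to the second bound.

	At $k=0$, the first equality in \eqref{eq:dbeta}, translation invariance and \eqref{eq:sumD} give
	\[\chi'(\beta)=\frac12\sum_wJ_w\sum_{u,v}D^{uv}_{0w}=\chi(\beta)^2\sum_wJ_w\big(1-\rho_\beta(w)\big)=\chi(\beta)^2\int\eps\,d\nu_\beta.\]
	By Claim~\ref{claim2}, there is $\delta_0>0$ with $\eta(\delta_0)\leq1/2$, and then $\int\eps\,d\nu_\beta\geq\delta_0/2$. So $(1/\chi)'\leq-\delta_0/2$ almost everywhere, and the first bound holds with $C_1=2/\delta_0$. This proves Claim~\ref{claim3}.

	To prove \eqref{eq:IRB}, fix $\beta_0<\beta_c$ and let
	\[\lambda:=\sup\{\eps(k)\hat G_\beta(k):\beta\leq\beta_0,\ k\in\T^d\}\leq2\chi(\beta_0)<\infty.\]
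	We must bound $\lambda$ independently of $\beta_0$, and we may assume $\lambda\geq16$. Choose $\beta_1\leq\beta_0$ and $k$ such that $M:=\hat G_{\beta_1}(k)$ satisfies $\lambda/2\leq\eps(k)M\leq\lambda$. Then $k\neq0$ and $M\geq4$. Since $\hat G_0=1$, Claim~\ref{claim3} with $t=\beta_1$ shows that $\beta_1\geq3/4$. Hence $\beta:=\beta_1-1/M\geq1/2$, and Claim~\ref{claim3} with $t=1/M$ gives
	\begin{equation}\label{eq:choice}
		\eps(k)\hat G_\beta(k)\geq\frac\lambda4,\qquad\eps(k)\chi(\beta)\leq C_1\lambda.
	\end{equation}

	The quantity $\sqrt{2\eps(k)}$ is the norm of $x\mapsto1-e^{ik\cdot x}$ in $\ell^2(J)$. So for $q=p+k$ we have $|\sqrt{\eps(q)}-\sqrt{\eps(p)}|\leq\sqrt{\eps(k)}$, and therefore
	\[\big(\eps(q)-\eps(p)\big)^2\leq\eps(k)\left(2\sqrt{\eps(q)}+\sqrt{\eps(k)}\right)^2\leq\eps(k)\big(8\eps(q)+2\eps(k)\big).\]
	Inserting this in \eqref{eq:twist} and dividing by $\eps(k)$, we find
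	\[\frac\lambda4\leq2+\int\big(8\eps(p+k)+2\eps(k)\big)\hat G_\beta(p+k)\,\nu_\beta(dp).\]
	By the definition of $\lambda$, the bound $\hat G_\beta\leq\chi(\beta)$ and \eqref{eq:choice}, the integrand is at most $(8+2C_1)\lambda$ everywhere. Where $\eps(p+k)>\delta$, it is at most $440\,\delta^{-3/2}$, by \eqref{eq:apriori}, $\eps\leq2$ and $\beta\geq1/2$. Thus for every $\delta>0$,
	\[\frac\lambda4\leq2+440\,\delta^{-3/2}+(8+2C_1)\,\eta(\delta)\,\lambda.\]
	By Claim~\ref{claim2}, we can choose $\delta$, depending only on $J$, so that $(8+2C_1)\eta(\delta)\leq1/8$. Then $\lambda\leq8(2+440\,\delta^{-3/2})$. Since $\beta_0<\beta_c$ was arbitrary, this proves \eqref{eq:IRB}.
\end{proof}

\subsection*{AI statement}
The proofs and the text of this note were produced by an AI system. They have not been refereed.

\end{document}
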